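# Bourgain's theorem on Riemann surfaces and plane domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bourgain proved that operators from the disc algebra into a space of cotype 2 are 2-summing. We show that on a finite Riemann surface with first Betti number $b$ this holds with a constant of order $\sqrt{\log b}$, and that this order is optimal. We then show that the constant is unbounded even among plane domains. In fact there is a plane domain $\Omega$ such that $A(\Omega)$ contains every finite dimensional space as an almost 1-complemented subspace, and $H^\infty(\Omega)$ contains the dual of every separable Banach space as a 1-complemented subspace.

---

Bourgain [B] extended Grothendieck's theorem to the disc algebra $A$, and Pisier [P2] found a short proof based on simultaneous liftings from $L^1/H^1$. The cotype 2 property of $L^1/H^1$ has since been carried over to weak\*-Dirichlet algebras [L], to noncommutative Hardy spaces [GHXZ], and to quotients of $L^1$ by subsequences of the Haar system [DKOS]. Nothing of the kind holds for all uniform algebras, since every Banach space is complemented in one [M].

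Here the disc is replaced by a multiply connected domain or surface. Bourgain's theorem passes easily to each fixed finite surface, but the constant so obtained depends on the conformal structure. In the plane one may hope for an absolute constant. Indeed, for every compact plane set $K$, the algebras $R(K)$ and $A(K)$ share with $A$ the Dunford–Pettis property [CT] and Pełczyński's property (V) [S]. We find the optimal bound for surfaces and show that there is no absolute constant in the plane. To my knowledge both results are new.

All Banach spaces are complex. The 2-summing norm $\pi_2(u)$ of $u:X\to Y$ is the least $C$ such that
$$\Big(\sum\|ux_i\|^2\Big)^{1/2}\le C\sup_{\|x^*\|\le1}\Big(\sum|x^*(x_i)|^2\Big)^{1/2}$$
for all finite sequences. For $X\subset L^\infty$ the supremum equals $\|(\sum|x_i|^2)^{1/2}\|_\infty$. The cotype 2 constant of $Y$ is the least $C_2$ such that $\sum\|y_i\|^2\le C_2^2\,\mathbb E\|\sum\epsilon_iy_i\|^2$, where the $\epsilon_i$ are random signs. The identity of an $n$-dimensional space has 2-summing norm $\sqrt n$, and a 2-summing $u$ extends to any superspace with norm at most $\pi_2(u)$. See [P1] for these facts.

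We say that $E$ is *$\lambda$-complemented* in $X$ if there are $J:E\to X$ and $Q:X\to E$ with $QJ=I$ and $\|J\|\|Q\|\le\lambda$. This relation is transitive, and the constants multiply. If $E=\ell_2^n$, then
$$\pi_2(Q)\ge\lambda^{-1}\sqrt n\,\|Q\|.\tag{1}$$

A *finite Riemann surface* $R$ is the interior of a connected compact Riemann surface with nonempty border. Its first Betti number is $b(R)$, which for a plane domain is the number of holes. We write $A(R)$ for the algebra of functions holomorphic on $R$ and continuous on $\overline R$, and use the same notation for any domain in the sphere. A *circle domain* is the complement in the sphere of finitely many disjoint closed discs of $\mathbb C$.

**Theorem 1:** *There is an absolute constant $K$ with the following properties. If $R$ is a finite Riemann surface with $b(R)\le b$ and $Y$ has cotype 2 constant $C_2$, then every operator $u:A(R)\to Y$ satisfies*
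$$\pi_2(u)\le KC_2\sqrt{\log(b+1+C_2)}\;\|u\|,\tag{2}$$
*and extends to $C(\partial R)$ with the same bound on its norm. Conversely, for every $b\ge1$ and every infinite dimensional $Y$, there are $R$ with $b(R)\le b$ and a nonzero $u:A(R)\to Y$ such that*
$$\pi_2(u)\ge K^{-1}\sqrt{\log(b+1)}\,\|u\|.$$

The case $b=0$ of (2) is Bourgain's theorem. The surfaces giving the lower bound have large genus. Our main result concerns genus zero.

**Theorem 2:** *(a) For every finite dimensional space $E$ and every $\varepsilon>0$, there is a circle domain $\Omega$ such that $E$ is $(1+\varepsilon)$-complemented in $A(\Omega)$ and in $H^\infty(\Omega)$.*

*(b) One can remove from the unit disc the origin and a sequence of disjoint closed discs converging to it, so that the remaining domain $\Omega$ has the following properties. Every finite dimensional space is $(1+\varepsilon)$-complemented in $A(\Omega)$ for every $\varepsilon>0$. The dual of every separable Banach space is 1-complemented in $H^\infty(\Omega)$.*

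**Corollary:** *For the domain in (b), there is an operator $A(\Omega)\to\ell_2$ which is not 2-summing and has no bounded extension to $C(\partial\Omega)$. Moreover $A(\Omega)^*$ has no finite cotype.*

We begin with Theorem 1, whose proof uses three known results.

(A) By [P2, Propositions 1 and 2], there is an absolute $C\ge1$ such that each class in $L^1(\mathbb C^n)/H^1(\mathbb C^n)$ has one representative whose norms in $L^1(\ell_1^n)$ and $L^1(\ell_2^n)$ are at most $C$ times the respective quotient norms. Hahn–Banach turns this into the following statement. If $x\in(H^\infty)^n$ and $x=y+z$ on $\mathbb T$, with
$$\|y\|_{L^\infty(\ell_\infty^n)}\le\lambda,\qquad \|z\|_{L^\infty(\ell_2^n)}\le\mu,\tag{3}$$
then $x$ has such a decomposition in $(H^\infty)^n$, with bounds $C\lambda$ and $C\mu$.

(B) Identify $H^\infty(R)$ with the functions of $H^\infty$ invariant under the group of the universal covering $\mathbb D\to R$. Let $\mathcal E$ be the conditional expectation on $L^\infty(\mathbb T)$ with respect to the invariant sets. Forelli [F] proved that $\mathcal E(H^\infty)\subset H^\infty(R)+N$, where $N\subset L^\infty(\mathbb T)$ has dimension $b(R)$.

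(C) The measures on $\partial R$ annihilating $A(R)$ are absolutely continuous, and the weak\* closure of $A(R)$ in $L^\infty(\partial R)$ is $H^\infty(R)$ (cf. [R]). Hence $A(R)^{**}=H^\infty(R)\oplus_\infty L^\infty(\nu)$ for some measure $\nu$.

**Proposition 1:** *Let $b(R)\le b$. If $x\in H^\infty(R)^n$ has a decomposition satisfying (3), then it has one in $H^\infty(R)^n$ with bounds $3C\lambda$ and $3C\sqrt{b+1}\,\mu$.*

**Proof:** Apply (A) and then $\mathcal E$, which fixes $x$ and contracts both norms. We get $x=y'+z'$ with bounds $C\lambda$ and $C\mu$, and with coordinates in $W=H^\infty(R)+N$. The quotient map $\kappa:W\to W/H^\infty(R)$ has rank at most $b$, so $\pi_2(\kappa)\le\sqrt b$.

Choose $w_i\in W$ with $\kappa w_i=\kappa z'_i=-\kappa y'_i$ and $\|w_i\|\le2\|\kappa z_i'\|$. Then
$$\max\|w_i\|\le2C\lambda,\qquad\Big(\sum\|w_i\|^2\Big)^{1/2}\le2C\sqrt b\,\mu .$$
The required decomposition is $x=(y'+w)+(z'-w)$. q.e.d.

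As in [B] and [P2] we shall use Maurey's extrapolation, so we must first know that $\pi_2(u)$ is finite. The argument for this is standard.

**Sublemma 1:** *Every operator $u$ from $A(R)$ into a space of cotype 2 is 2-summing.*

**Proof:** Embed $\overline R$ in an open Riemann surface. Near the $j$-th boundary curve take an annular coordinate $z_j$ in which $R$ is given by $|z_j|<1$. For $F\in A(R)$, let $P_jF\in A$ be the part of its Laurent series in $z_j$ with exponents $\ge0$.

Let $\chi_j$ be a smooth cut-off supported in this annulus and equal to 1 near the curve. For $h\in A$, solve $\bar\partial g=h(z_j)\bar\partial\chi_j$ on $R$ by means of a Cauchy kernel of the larger surface [BS]. Put $S_jh=\chi_jh(z_j)-g\in A(R)$.

The function $F-\sum S_jP_jF$ continues holomorphically to a fixed neighbourhood of $\overline R$, with a bound $O(\|F\|)$. So $I-\sum S_jP_j$ is compact, and there is an operator $B$ such that $I-B\sum S_jP_j$ has finite rank. Each $uBS_j$ is defined on $A$, hence is 2-summing by Bourgain's theorem. q.e.d.

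The lower bound comes from adjoining square roots, a device going back to Cole (cf. [G]).

**Proposition 2:** *For each $n$ there is a finite Riemann surface $R$ with $b(R)\le100^n$ such that $\ell_2^n$ is 3-complemented in $A(R)$.*

**Proof:** Take a $\frac12$-net $\theta^1,\dots,\theta^m$ of the unit sphere of $\ell_2^n$, with $m\le25^n$ and all coordinates $\theta^s_j\ne0$. Then $\|c\|\le2\max_s|\sum_j\theta_j^sc_j|$ for $c\in\ell_2^n$. Put
$$\psi_j(\zeta)=\beta_j+\sum_{s=1}^m\frac{(\theta_j^s)^2}{(\zeta-s)^2},\qquad 1\le j\le n,$$
choosing the $\beta_j\ne0$ successively so that the $2mn$ zeros of these functions are all distinct. For small $t>0$, let $\Omega_t$ be the sphere without the discs $|\zeta-s|\le t$, and let
$$R=\{(\zeta,x)\in\Omega_t\times\mathbb C^n:\ x_j^2=t^2\psi_j(\zeta)\ \text{ for all }j\}.$$
This is a smooth $2^n$-sheeted branched cover of $\Omega_t$. It is connected, since a turn around a zero of $\psi_j$ changes the sign of $x_j$ alone. Its Euler characteristic is $2^n(2-m-mn)$, so $b(R)\le2^nm(n+1)\le100^n$.

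Below, the implied constants do not depend on $t$. Over the circle $\zeta=s+t/w$, $|w|=1$, lie $2^n$ boundary curves, indexed by signs $\epsilon$, on which
$$x_j=\epsilon_j\theta_j^sw+O(t).\tag{4}$$
Thus $Jc=\sum c_jx_j$ defines an operator $\ell_2^n\to A(R)$ of norm at most $1+O(t)$.

Let $F\in A(R)$, $\|F\|\le1$. Decomposing $F$ under the changes of sign of the $x_j$ gives
$$F=\sum_{I\subset\{1,\dots,n\}}h_I(\zeta)\prod_{j\in I}x_j .$$
At a branch value $\zeta_0$ we have $h_I=O(|\zeta-\zeta_0|^{-1/2})$, so the singularity is removable. Hence $h_I\in A(\Omega_t)$, and $\|h_I\|=O(1)$ by (4). Put $QF=(h_{\{j\}}(\infty))_j$, so that $QJ=I$.

Write $h_I$ as $h_I(\infty)$ plus its principal parts at the $m$ holes. On the $s$-th circle, the $s$-th principal part contains only positive powers of $w$, and the others are $O(t)$. So the Fourier coefficient of $w$ in $F$, on the curve indexed by $\epsilon$, is
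$$a_s+\sum_j\epsilon_j\theta_j^s(QF)_j+O(t),$$
where $a_s$ comes from $h_\emptyset$ and does not depend on $\epsilon$. This coefficient has modulus at most 1. Subtracting the cases $\epsilon=\pm(1,\dots,1)$ gives $|\sum_j\theta_j^s(QF)_j|\le1+O(t)$. Therefore $\|Q\|\le2+O(t)$. q.e.d.

**Proof of Theorem 1:** By Sublemma 1, $u$ extends to a 2-summing operator from $X=A(R)^{**}$ into $Y$, with the same norms. Proposition 1 holds for $X$ as well, by (C), since it is trivial on the summand $L^\infty(\nu)$.

Let $f_1,\dots,f_m\in X$ with $\sum|f_i|^2\le1$, and put $x_\epsilon=\sum\epsilon_if_i$. At almost every point we have $\mathbb E|x_\epsilon|^4\le3$ and $\mathbb P(|x_\epsilon|>\lambda)\le4e^{-\lambda^2/2}$. Hence
$$\mathbb E|x_\epsilon|^21_{\{|x_\epsilon|>\lambda\}}\le4e^{-\lambda^2/4}.$$
Proposition 1, applied to the $2^m$-tuple $(x_\epsilon)$, gives $x_\epsilon=y_\epsilon+z_\epsilon$ in $X$ with
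$$\|y_\epsilon\|\le3C\lambda,\qquad\big\|(\mathbb E|z_\epsilon|^2)^{1/2}\big\|_\infty\le6C\sqrt{b+1}\,e^{-\lambda^2/8}.\tag{5}$$
Since $(\sum\|uf_i\|^2)^{1/2}\le C_2(\mathbb E\|ux_\epsilon\|^2)^{1/2}$, it follows that
$$\pi_2(u)\le3CC_2\lambda\|u\|+6CC_2\sqrt{b+1}\,e^{-\lambda^2/8}\pi_2(u).$$
With $\lambda^2=8\log(12CC_2\sqrt{b+1})$ we obtain $\pi_2(u)\le6CC_2\lambda\|u\|$. This proves (2), and with it the extension property.

For the converse we may assume $b\ge100$, because $\pi_2(u)\ge\|u\|$ always. Apply Proposition 2 with the largest $n$ such that $100^n\le b$. Compose $Q$ with a 2-isomorphic embedding of $\ell_2^n$ in $Y$, given by Dvoretzky's theorem. By (1), the resulting operator satisfies $\pi_2(u)\ge\sqrt n\|u\|/6$. q.e.d.

We turn to plane domains. The idea is to place many copies of a disc along a tree, so that the principal parts of a bounded holomorphic function become, up to small errors, the increments of a bounded martingale. The depth of the tree is chosen so that terms of order less than $d$ must be small on average, while terms of order at least $d$ are too weak to accumulate.

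Let $\mathcal H_d$ be the space of bounded holomorphic functions on $\{|\zeta|>1\}$ which are $O(\zeta^{-d})$ at infinity, with the supremum norm.

**Proposition 3:** *Let $d\ge1$ and $\eta>0$. There is a finite family $(\phi_v)_{v\in V}$ of nonconstant complex affine maps, with disjoint discs $D_v=\phi_v(\overline{\mathbb D})$, and there are weights $\alpha_v\ge0$ of sum 1, such that the following holds. Let $G$ be the complement of $\bigcup D_v$ in the sphere.*

*(i) For $h\in\mathcal H_d$ and $v\in V$, we have $\big|\sum_{w\ne v}h\circ\phi_w^{-1}\big|\le\eta\|h\|$ on $D_v$.*

*(ii) Let $F\in H^\infty(G)$ with $\|F\|\le1$, and let $\sum_{j\in\mathbb Z}a_j\zeta^j$ be the Laurent series, just outside the unit circle, of*
$$MF=\sum_v\alpha_v\,F\circ\phi_v .$$
*Then $|a_{-j}|\le\eta$ for $0<j<d$, and $|\sum_{j>0}a_j\zeta^j|\le\eta$ for $|\zeta|\le1$.*

**Proof:** Let $L\ge16$ be an integer, and put $N=2d$ and $n=L^{2d-1}$. Consider the words $v=(\omega_1,\dots,\omega_k)$ of length $|v|=k\le n$ whose letters are $N$-th roots of unity. Write $v|i$ for the initial segment of length $i$. For $\delta>0$ put
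$$\phi_v(\zeta)=L\sum_{i=1}^k\delta^{i-1}\omega_i+\delta^k\zeta .$$
Let $w\ne v$. As $\delta\to0$ we have, uniformly for $|\zeta|\le1$,
$$\phi_w^{-1}\phi_v(\zeta)\longrightarrow\begin{cases}L\omega_i&\text{if }w=v|(i-1),\\ \infty&\text{if }w\text{ is not an initial segment of }v.\end{cases}\tag{6}$$
The first case is immediate. In the second, the longest common initial segment has a length $l<|w|$, and $|\phi_v(\zeta)-\phi_w(0)|$ is bounded below by a constant times $\delta^l$. In particular the discs $D_v$, taken over all words, are disjoint for small $\delta$.

The series $\sum_{j\ge1}c_j\zeta^{-j}$ with $|c_j|\le1$ are equicontinuous on $\{|\zeta|\ge2\}\cup\{\infty\}$ and vanish at $\infty$. So the terms $o(1)$ below, which refer to $\delta\to0$ with $L$ fixed, are uniform in $h$, $F$ and $\zeta$.

Define
$$\sigma_v=\Big(\sum_{i\le|v|}(L\omega_i)^{-j}\Big)_{d\le j<N}\in\ell_2^d .$$
Let $V$ be the set of words with $|v|<n$ and $\|\sigma_{v|i}\|\le L^{-1/4}$ for all $i\le|v|$. It contains all initial segments of its elements.

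For a uniformly random word $v$ of length $n$, the sequence $(\sigma_{v|i})_i$ is a martingale, and $\mathbb E\|\sigma_v\|^2\le2nL^{-2d}=2/L$. By Kolmogorov's maximal inequality, its norm ever exceeds $L^{-1/4}$ with probability at most $2L^{-1/2}\le1/2$. Hence
$$Z=\sum_{v\in V}N^{-|v|}\ge n/2 .$$
We take $\alpha_v=N^{-|v|}/Z$.

To prove (i), let $h=\sum_{j\ge d}c_j\zeta^{-j}$ have norm 1, so that $\sum|c_j|^2\le1$. By (6), the sum in (i) equals $\sum_{i\le|v|}h(L\omega_i)+o(1)$. Separating the exponents $j<N$ from the others, we find
$$\Big|\sum_{i\le|v|}h(L\omega_i)\Big|\le\|\sigma_v\|+2nL^{-N}\le L^{-1/4}+2/L .\tag{7}$$

To prove (ii), let $a_j(v)$ be the Laurent coefficients of $F\circ\phi_v$, for any word $v$. They have modulus at most 1. Put $h_v=\sum_{j>0}a_{-j}(v)\zeta^{-j}$, which is zero if $v\notin V$. By Liouville's theorem, $F=F(\infty)+\sum_wh_w\circ\phi_w^{-1}$. So (6) gives, for $|\zeta|\le1$,
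$$\sum_{j\ge0}a_j(v)\zeta^j=F(\infty)+\sum_{i\le|v|}h_{v|(i-1)}(L\omega_i)+o(1).\tag{8}$$
The right side is independent of $\zeta$ up to $o(1)$. This proves the second assertion of (ii) for small $\delta$.

Now take $\zeta=0$ and $|v|=n$ in (8). Discarding the exponents $j\ge N$ costs at most $2/L$. For small $\delta$ we get
$$\Big|\sum_{i=1}^n\sum_{j=1}^{N-1}a_{-j}\big(v|(i-1)\big)L^{-j}\omega_i^{-j}\Big|\le3 .$$
For a random $v$, the terms of this double sum are pairwise orthogonal. Consequently, for $0<j<d$,
$$\sum_{v\in V}N^{-|v|}|a_{-j}(v)|^2\le9L^{2j}\le9n/L ,$$
and therefore
$$|a_{-j}|^2\le\sum_{v\in V}\alpha_v|a_{-j}(v)|^2\le18/L .\tag{9}$$
In view of (7) and (9), it suffices to choose $L$ large and then $\delta$ small. q.e.d.

Put $Th=\sum_{v\in V}h\circ\phi_v^{-1}$. If $h\in\mathcal H_d$ is rational with its poles in $\mathbb D$, then $(Th)\circ\phi_v-h$ is holomorphic on $\overline{\mathbb D}$. By (i) and the maximum principle,
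$$|(Th)\circ\phi_v-h|\le\eta\|h\|\ \text{ on }\overline{\mathbb D},\qquad\|Th\|_{H^\infty(G)}\le(1+\eta)\|h\|.\tag{10}$$

We shall apply Proposition 3 twice, each time through the following observation.

**Sublemma 2:** *Let $S$ be finite and $E\subset\ell_\infty(S)$. Suppose that $J:E\to X$ and $U:X\to\ell_\infty(S)$ satisfy*
$$\|J\|\le1+\tau,\quad\|U\|\le1,\quad\|UJy-y\|\le\tau\|y\|,\quad\operatorname{dist}(Ux,E)\le\tau\|x\|$$
*for all $y\in E$ and $x\in X$. If $\tau$ is small, then $J$ has a left inverse $Q$ which factors through $U$ and has norm at most $1+O(\tau)$. The constants depend only on $E\subset\ell_\infty(S)$.*

**Proof:** Fix a projection $\Pi$ of $\ell_\infty(S)$ onto $E$. Then $\|\Pi U-U\|\le(1+\|\Pi\|)\tau$ and $\|\Pi UJ-I\|\le\|\Pi\|\tau$. Take $Q=(\Pi UJ)^{-1}\Pi U$. q.e.d.

Let $\mathcal P_l$ be the space of polynomials of degree less than $l$, with $\mathcal P_0=\{0\}$. Denote by $\mathcal C_k$ the class of spaces
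$$E=\rho\,\mathcal P_l+\operatorname{span}(e_1,\dots,e_k)\subset\ell_\infty(S),$$
where $S\subset\mathbb C$ is finite, $\rho$ is a function on $S$ without zeros, $l\ge0$, and $e_1,\dots,e_k$ are arbitrary vectors. Thus $\mathcal C_0$ consists of weighted spaces of polynomials, while $\mathcal C_k$ contains every $k$-dimensional subspace of $\ell_\infty(S)$. The arbitrary vectors can be removed one at a time.

**Proposition 4:** *Let $k\ge1$ and $\varepsilon>0$. Every $E\in\mathcal C_k$ is $(1+\varepsilon)$-complemented in some $E'\in\mathcal C_{k-1}$.*

**Proof:** We may assume $E\notin\mathcal C_{k-1}$. Then $l<|S|$ and the $e_i$ are independent modulo $\rho\mathcal P_l$. So each $y\in E$ has a unique expression
$$y=\rho p+\sum_{i\le k}x_ie_i,\qquad p\in\mathcal P_l .$$
Choose a polynomial $q$ with $\rho q=e_k$ on $S$. Its degree $m$ is at least $l$. After a dilation of the plane, $S$ and the zeros of $q$ lie in $\mathbb D$. Put $d=m-l+1$, so that $p/q\in\mathcal H_d$ for $p\in\mathcal P_l$. Fix $c>0$ such that
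$$c\,\big(|x_k|+2\|p/q\|_{\mathcal H_d}\big)\le\|y\|\qquad(y\in E).\tag{11}$$
Now apply Proposition 3 with this $d$ and a small $\eta\le1$. The implied constants below do not depend on $\eta$.

Let $q_v=q\circ\phi_v^{-1}$ and $B=\prod_vq_v$. Let $\mathcal R$ be the space of rational functions $P/B$ with $\deg P\le\deg B$. It is a finite dimensional subspace of $H^\infty(G)$. So there is a finite set $S_0\subset G\cap\mathbb C$ such that $\|F\|_{H^\infty(G)}\le2\max_{S_0}|F|$ for all $F\in\mathcal R$.

Let $S'$ be the disjoint union of $S_0$ and the sets $\phi_v(S)$. For $F\in\mathcal R$ and $x\in\mathbb C^{k-1}$, define $[F,x]\in\ell_\infty(S')$ by
$$[F,x](z)=cF(z)\qquad(z\in S_0),$$
$$[F,x](\phi_v(s))=\rho(s)\,(q_vF)(\phi_v(s))+\sum_{i<k}x_ie_i(s)\qquad(s\in S,\ v\in V).$$
If $F=P/B$, then $q_vF=P/\prod_{w\ne v}q_w$, and this denominator has no zero in $D_v$. So the definition makes sense, and $[P/B,0]=\rho'P$ for a fixed function $\rho'$ without zeros on $S'$. Hence the space $E'$ of all the $[F,x]$ belongs to $\mathcal C_{k-1}$.

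Define $J:E\to E'$ and $U:E'\to\ell_\infty(S)$ by
$$Jy=\big[\,x_k+T(p/q),\ (x_i)_{i<k}\big],\qquad Uy'(s)=\sum_v\alpha_v\,y'(\phi_v(s)).$$
Clearly $\|U\|\le1$. By (10) and (11), we have $|Jy|\le\|y\|$ on $S_0$. By (10) and the identity $\rho q=e_k$,
$$Jy(\phi_v(s))=y(s)+O(\eta)\|y\| .$$
So $\|J\|\le1+O(\eta)$ and $\|UJy-y\|=O(\eta)\|y\|$.

Finally, let $y'=[F,x]$ have norm at most 1. Then $\|F\|_{H^\infty(G)}\le2/c$. Since $q\cdot MF$ is holomorphic on $\overline{\mathbb D}$, the Laurent series of $MF$ has the form
$$MF=a_0+g/q+r,\qquad g/q=\sum_{j>0}a_{-j}\zeta^{-j},\qquad r=\sum_{j>0}a_j\zeta^j,$$
where $g$ is a polynomial of degree less than $m$. By (ii), $r=O(\eta)$ on $\overline{\mathbb D}$.

For $i\ge l$, the coefficient of $\zeta^i$ in $g=q\sum_{j>0} a_{-j}\zeta^{-j}$ involves only the $a_{-j}$ with $j\le m-l=d-1$. By (ii), these are $O(\eta)$. Thus $g$ is within $O(\eta)$ of some $g_0\in\mathcal P_l$, and
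$$Uy'=\rho\,q\,MF+\sum_{i<k}x_ie_i=\rho g_0+a_0e_k+\sum_{i<k}x_ie_i+O(\eta).$$
So $\operatorname{dist}(Uy',E)=O(\eta)$, and Sublemma 2 applies. q.e.d.

It remains to remove the weight $\rho$. We do this by encoding it in the radii of small holes.

**Proposition 5:** *Let $E\in\mathcal C_0$ and $\varepsilon>0$. There are a circle domain $\Omega$ and operators $J:E\to A(\Omega)$, $Q:H^\infty(\Omega)\to E$ with $QJ=I$ and $\|J\|\|Q\|\le1+\varepsilon$. Moreover $Q1=0$, and each $Jy$ is a rational function vanishing at $\infty$.*

**Proof:** Write $E=\rho\mathcal P_l\subset\ell_\infty(S)$. We may assume that $S\subset\mathbb D$ and $l\le|S|$. Put
$$q(\zeta)=\prod_{s\in S}(\zeta-s),\qquad d=|S|-l+1,\qquad\gamma_s=\frac1{\rho(s)q'(s)} .$$
For $y\in\ell_\infty(S)$ let $h_y(\zeta)=\sum_s\gamma_sy(s)/(\zeta-s)$. By Lagrange's formula, $h_y=p/q$, where $\deg p<|S|$ and $\rho p=y$ on $S$. Hence $y\in E$ if and only if $h_y\in\mathcal H_d$, that is, if and only if
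$$\sum_s\gamma_s\,y(s)\,s^{j-1}=0\qquad(0<j<d).\tag{12}$$

For small $t>0$, the closed discs $\Delta_s$ with centre $s$ and radius $t|\gamma_s|$ are disjoint and lie in $\mathbb D$. Apply Proposition 3 with $\eta=t^2$, and let $\Omega$ be the complement of all the discs $\phi_v(\Delta_s)$. Then $\Omega\supset G$. For $F\in H^\infty(\Omega)$, the function $MF$ is holomorphic and bounded by $\|F\|$ on $\overline{\mathbb D}\setminus\bigcup\Delta_s$. Define
$$Jy=t\,Th_y,\qquad UF(s)=\frac1{2\pi i\,t\gamma_s}\int_{\partial\Delta_s}MF(\zeta)\,d\zeta ,$$
the integral being a limit over slightly larger circles.

We have $\|U\|\le1$ and $U1=0$, and $UJy=y$ by the residue theorem. On $\partial\Delta_s$ we have $|th_y|\le(1+O(t))\|y\|$. So $\|J\|\le1+O(t)$, by (10) and the maximum principle.

Let $\|F\|\le1$ and $0<j<d$. By Cauchy's theorem, the Laurent coefficient $a_{-j}$ of $MF$ is
$$a_{-j}=\sum_s\frac1{2\pi i}\int_{\partial\Delta_s}MF(\zeta)\,\zeta^{j-1}d\zeta=t\sum_s\gamma_s\,UF(s)\,s^{j-1}+O(t^2).$$
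By (ii), $|a_{-j}|\le t^2$. So $UF$ satisfies the fixed linear equations (12) up to $O(t)$, and therefore $\operatorname{dist}(UF,E)=O(t)$. We conclude by Sublemma 2. q.e.d.

**Proof of Theorem 2:** A space of dimension $k$ embeds almost isometrically in some $\ell_\infty(S)$, and its image belongs to $\mathcal C_k$. Applying Proposition 4 $k$ times, and then Proposition 5, we obtain (a). The resulting $J$ and $Q$ keep the additional properties in Proposition 5.

For (b) we assemble finitely connected domains, as is done for the corona problem in [Be]. Choose finite dimensional spaces $(E_n)_{n\ge1}$ such that every nonzero finite dimensional space is the Banach–Mazur limit of a subsequence. By (a) and an affine change of variable, there are circle domains $\Omega_n$ whose complements $K_n$ lie in $\{|z-4^n|<4^{-n}\}$, with corresponding operators normalized so that
$$Q_nJ_n=I_{E_n},\qquad\|J_n\|=1-2^{-n},\qquad\|Q_n\|\to1 .$$
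Let $\Omega=\mathbb C\setminus\bigcup K_n$. We claim that for $x_n\in E_n$ with $\|x_n\|\le1$,
$$\sum_n|J_nx_n(z)|\le1\qquad(z\in\Omega).\tag{13}$$

By Schwarz's lemma, $|J_nx_n(z)|\le4^{-n}/|z-4^n|$ when $|z-4^n|\ge4^{-n}$. This gives locally uniform convergence, and it gives (13) if $|z-4^n|\ge1$ for all $n$. If $|z-4^m|<1$, then $|z-4^n|\ge4^m/2$ for $n\ne m$. The terms with $n\ne m$ then add up to at most $2^{-m}$, and (13) follows again.

For $F\in H^\infty(\Omega)$, let $P_nF$ be the part with exponents $\le0$ of its Laurent series in $4^{-n}<|z-4^n|<1$. The remaining part is bounded by $\|F\|/(4^n-1)$ on $|z-4^n|\le4^{-n}$. So $P_n$ maps $H^\infty(\Omega)$ into $H^\infty(\Omega_n)$, and $\|P_n\|\to1$. Since $Q_n1=0$, every bounded sequence $(x_m)$ satisfies
$$Q_nP_n\Big(\sum_mJ_mx_m\Big)=x_n .\tag{14}$$

If $|z-a|\le r$ is one of the removed discs, the map $z\mapsto r/(z-a)$ takes $\Omega$ to a domain of the form described in (b). It takes the functions $J_nx$ to rational functions with poles off the closure of that domain. The pairs $J_n$, $Q_nP_n$ therefore prove the assertion about $A(\Omega)$.

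The last step follows Johnson [J]. Let $X\ne\{0\}$ be separable, and let $(X_k)$ be an increasing sequence of nonzero finite dimensional subspaces with dense union. Choose $n_1<n_2<\cdots$ and isomorphisms $\beta_k:X_k^*\to E_{n_k}$ with $\|\beta_k\|=1$ and $\|\beta_k^{-1}\|\to1$. With $\mathcal U$ a free ultrafilter on the indices $k$, put
$$Jx^*=\sum_kJ_{n_k}\beta_k(x^*|_{X_k}),\qquad QF(x)=\lim_{\mathcal U}\,\big(\beta_k^{-1}Q_{n_k}P_{n_k}F\big)(x)\quad\Big(x\in\bigcup X_k\Big).$$
By (13) and the bounds on $Q_n$ and $P_n$, these formulas define contractions $J:X^*\to H^\infty(\Omega)$ and $Q:H^\infty(\Omega)\to X^*$. By (14), $QJ=I$. q.e.d.

**Proof of the Corollary:** If all operators $A(\Omega)\to\ell_2$ were 2-summing, the closed graph theorem would give a uniform constant, contrary to (1). An operator which is not 2-summing cannot extend to $C(\partial\Omega)$, by Grothendieck's theorem. Finally, the spaces $\ell_1^n$ are uniformly complemented in $A(\Omega)$, so its dual contains the $\ell_\infty^n$ uniformly. q.e.d.

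**Final Remarks:**

1) The embeddings $J_n$ take values in the rational functions, and their left inverses are defined on $H^\infty(\Omega)$. So the Corollary holds equally for $R(\overline\Omega)$. More generally, no closed space between $R(\overline\Omega)$ and $H^\infty(\Omega)$ satisfies Bourgain's theorem or has a dual of finite cotype.

2) Both $\ell_2$ and $\ell_1$ are complemented in $H^\infty(\Omega)$. Hence this space has neither the Dunford–Pettis property nor property (V), whereas $R(\overline\Omega)$ has both, by [CT] and [S].

3) The best constant in Bourgain's theorem for plane domains with at most $b$ holes tends to infinity by Theorem 2, and is $O(\sqrt{\log b})$ by Theorem 1. I do not know its exact order. Each use of Proposition 4 increases the number of points enormously, so the construction gives only very slow growth.
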